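\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\del}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbM}{{\mathbb M}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\Div}{\operatorname{div}}
\begin{document}
\title[Stochastic Arnold diffusion]{Stochastic Arnold diffusion across resonances\\ with hyperbolic fast motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37J40 Secondary: 34C29, 37D30, 60F17}
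\keywords{Arnold diffusion, resonances, averaging, diffusion approximation, mixing, Anosov diffeomorphisms.}

\begin{abstract}\noindent
An integrable twist map $(\te,r)\mapsto(\te+\nabla h(r),r)$ of $\bbT^d\times\bbR^d$, with $d\geq1$ and $h$ uniformly convex, is coupled to a chaotic motion by an arbitrary smooth Hamiltonian perturbation of size $\ve$. The chaotic motion is either an exponentially mixing stationary sequence or a symplectic Anosov diffeomorphism. In the second case the coupling acts in both directions and the whole system is one smooth symplectic map. We show that for absolutely continuous initial distributions the actions $r_{[t/\ve^2]}$ converge to the diffusion with the generator $\frac12\Div(a\nabla)$, where $a$ is given by the quasilinear formula. For Lipschitz initial densities the two processes can be realized on one probability space so that they stay $C\ve^\del$-close on $[0,T]$ outside an event of probability $C\ve^\del$. No resonances are excluded and no genericity of the perturbation is assumed.
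\end{abstract}
\maketitle

\section{Introduction}

Let $F_0(\te,r)=(\te+\nu(r),r)$, $\nu=\nabla h$, be an integrable twist map of $\bbA=\bbT^d\times\bbR^d$. Let $z_n=(\te_n,r_n)$ be obtained by composing exact symplectic maps of the form
\begin{equation}\label{1.1}
z_{n+1}=F_0\big(z_n+\ve X_{S(\cdot,\xi(n))}(z_n)+O(\ve^2)\big),
\end{equation}
where $X_S=(\partial_rS,-\partial_\te S)$ and $\xi(n)$ is a chaotic motion. This is the a priori chaotic model of the instability discovered by Arnold \cite{Ar}. Chirikov \cite{Ch} predicted that actions driven by a chaotic degree of freedom perform a true diffusion, with coefficients determined by the power spectrum of the forcing (see also the stochastic pump model in Chapter 6 of \cite{LL}). For (\ref{1.1}) the prediction is that $r_{[t/\ve^2]}$ converges to a diffusion process as $\ve\to0$.

Most rigorous results construct particular drifting orbits (see \cite{Mo}, \cite{GT}), or special sets of orbits which imitate a random walk or a Brownian motion (see \cite{MS}, \cite{CG}). The work closest to ours is by Castej\'on, Guardia and Kaloshin \cite{CGK}. They obtain a diffusion limit when $d=1$, the $\xi(n)$ are independent fair signs and the perturbation is a trigonometric polynomial in $\te$, under nondegeneracy conditions and, in general, away from resonances. The earlier preprint \cite{CK} discusses also the finitely many resonances of that model by means of diffusions on graphs. These papers are motivated by the skew products which arise on normally hyperbolic laminations in Arnold's example (see \cite{KZZ}). To the best of our knowledge the prediction remained open for general smooth perturbations, for $d\geq2$, and for Liouville distributed initial conditions in a symplectic system where $z_n$ acts back on $\xi(n)$.

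A second line of research concerns diffusion limits in averaging. Centered random perturbations of integrable systems were treated in \cite{CE} and \cite{FW}. Fully coupled deterministic systems whose entire fast motion is mixing were treated in \cite{Do} and \cite{DL}, and approximations on a common probability space with polynomial errors were obtained in \cite{Ki} and \cite{FK}. These results do not cover (\ref{1.1}), whose fast motion $(\xi,\te)$ is never mixing. It is not even ergodic on the dense web of resonant surfaces
\begin{equation}\label{1.2}
k\cdot\nu(r)\in\bbZ,\qquad k\in\bbZ^d\setminus\{0\}.
\end{equation}
The mean of $S$ over $\xi$ moves the actions by $O(\ve)$ at each of $\ve^{-2}$ steps, and near (\ref{1.2}) no normal form removes it. It creates islands and separatrices there, and the orbit crosses them all the time. The small measure of these zones does not dispose of them, since even a thin layer could reflect or deflect a diffusion.

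The purpose of this paper is to prove the prediction for every $d$, uniformly convex $h$ and every smooth perturbation with bounded derivatives, on the whole action space and with a polynomial error. We do this both for skew products and for fully coupled symplectic maps. Chirikov's conjecture for a priori stable and a priori unstable systems is not addressed here.

Our starting point is an idea of Kifer \cite{Ki}. In order to use mixing he replaces $\xi(n)$ by its conditional expectation on a finite window. The slow dynamics would amplify the resulting error exponentially, and he prevents this by a change of variables. We let the windows widen with the distance from the present and use a volume preserving change of variables. This works in both directions of time, which allows us to handle resonances by the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ} (see also \cite{FPS}, and \cite{BR} for Dirichlet form methods in averaging). That decomposition permits changes of a test function which are small only in the Sobolev norm $H^1$. We show, using Nekhoroshev's geometry of resonances \cite{Ne}, that such a change suffices to cancel all small divisors. The dynamics inside resonant zones never has to be analyzed.

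\section{Preliminaries and main results}
\subsection{Skew product case}
Throughout, $\bbT=\bbR/\bbZ$ and $h\in C^\infty(\bbR^d)$ has bounded derivatives of each order $\geq2$ and satisfies
\begin{equation}\label{2.1}
D^2h\geq c_0\,\mathrm{Id}\quad\mbox{for some }c_0>0.
\end{equation}
We write $\langle\cdot\rangle$ for the average over $\te\in\bbT^d$ and $\{f,g\}=\partial_\te f\cdot\partial_rg-\partial_rf\cdot\partial_\te g$.

Let $\xi(n)$, $n\in\bbZ$, be a bounded stationary sequence in $\bbR^q$ on a probability space $(\Omega,\cF,P)$. Let $\cF_{kl}\subset\cF$, $-\infty\leq k\leq l\leq\infty$, be $\sigma$-algebras which increase with the interval $[k,l]$. Set
\begin{gather*}
\alpha(n)=\sup\{|P(B\cap B')-P(B)P(B')|:\,B\in\cF_{-\infty,k},\,B'\in\cF_{k+n,\infty},\,k\in\bbZ\},\\
\rho(n)=\sup_k\|\xi(k)-E(\xi(k)|\cF_{k-n,k+n})\|_\infty
\end{gather*}
and assume that for some $C,c>0$,
\begin{equation}\label{2.2}
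\alpha(n)+\rho(n)\leq Ce^{-cn}.
\end{equation}

Let $S^t(z,\xi)$, $t\in[0,1]$, be a function each of whose derivatives in $(t,z)$, of any order $\geq0$, is bounded and uniformly Lipschitz in $\xi\in\bbR^q$. Define the Hamiltonian isotopy $\Phi^\xi_t$ of $\bbA$ by $\partial_t\Phi^\xi_t=X_{S^t(\cdot,\xi)}\circ\Phi_t^\xi$, $\Phi^\xi_0=\mathrm{id}$. The precise form of (\ref{1.1}) is
\begin{equation}\label{2.3}
z_{n+1}=F_0\big(\Phi_\ve^{\xi(n)}(z_n)\big),\qquad n\in\bbZ.
\end{equation}
Put $S=S^0$, $\bar S(z)=ES(z,\xi(0))$, $\tilde S=S-\bar S$ and
\begin{equation}\label{2.4}
a_j(r)=E\big\langle\partial_\te\tilde S(F_0^jz,\xi(j))\otimes\partial_\te\tilde S(z,\xi(0))\big\rangle,\qquad a=\sum_{j\in\bbZ}a_j.
\end{equation}
In terms of the Fourier coefficients $\tilde S_k(r,\xi)$ in $\te$,
\begin{equation}\label{2.5}
a_j(r)=4\pi^2\sum_k(k\otimes k)\,e^{2\pi ijk\cdot\nu(r)}E\big(\tilde S_k(r,\xi(j))\overline{\tilde S_k(r,\xi(0))}\big).
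\end{equation}
Thus the $k$-th harmonic contributes to $a$ its spectral density at the frequency $k\cdot\nu(r)$, which is the quasilinear formula. We will see that $a$ is symmetric, nonnegative and has bounded derivatives of all orders. Hence $a^{1/2}$ is Lipschitz continuous (see Section 5.2 in \cite{SV}), and the equation
\begin{equation}\label{2.6}
d\Xi(t)=a^{1/2}(\Xi(t))\,dW(t)+\tfrac12\Div a(\Xi(t))\,dt,
\end{equation}
where $W$ is a standard Brownian motion, has a unique solution. Its generator is $\cL=\frac12\Div(a\nabla)$.

We regard the orbit as a function of $(\omega,z_0)$ and denote by $\bbM$ the product of $P$ and the Lebesgue measure on $\bbA$. The initial distribution will be a probability $Q=p\,\bbM$ whose density $p=p(\xi(0),z_0)$ may depend on $\ve$ and satisfies
\begin{equation}\label{2.7}
p\leq\ve^{-\del},\qquad\mathrm{Lip}\,p\leq\ve^{-1},\qquad p=0\ \mbox{ for }|r_0|>R.
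\end{equation}

\begin{theorem}\label{thm1}
Assume (\ref{2.1}) and (\ref{2.2}). There exists $\del>0$ such that for any $T,R>0$ there is $C>0$ with the following property. For each $\ve\in(0,1)$ and $Q$ satisfying (\ref{2.7}), the sequence $r_n$, distributed according to $Q$, and a solution $\Xi$ of (\ref{2.6}), with $\Xi(0)$ distributed as $r_0$, can be realized on one probability space so that
\begin{equation}\label{2.8}
\mathrm{Prob}\Big\{\sup_{0\leq t\leq T}|r_{[t/\ve^2]}-\Xi(t)|>C\ve^\del\Big\}\leq C\ve^\del.
\end{equation}
In particular, the Prokhorov distance between the two distributions is at most $C\ve^\del$.
\end{theorem}

The proof goes through a quantitative martingale problem. We replace a test function $\psi(r)$ by a function $\hat\psi$ with $k\cdot\nabla\hat\psi=0$ near each relevant surface (\ref{1.2}), and for $\hat\psi$ the usual corrector is well defined everywhere. The function $\cL(\psi-\hat\psi)$ is very large. Its time sum, however, is approximately the difference of a backward and a forward martingale, and both are controlled by the small norm $\|\nabla(\psi-\hat\psi)\|_{L^2}$.

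\begin{remark}\label{rem}
The limit does not depend on $\bar S$, and $a$ may degenerate. Approximating densities in $L^1$ we obtain weak convergence for every fixed integrable density $p$. Condition (\ref{2.7}) also allows $z_0$ to be spread over a ball whose radius is a small power of $\ve$, and then the limiting diffusion starts at a point. Unlike \cite{CGK}, we do not treat a fixed initial point or maps which are not symplectic.
\end{remark}

Condition (\ref{2.2}) holds when $\xi(n)$ is a H\"older observable along an orbit of a mixing subshift of finite type, or of a mixing Axiom A basic set, with a Gibbs measure (see \cite{Bow}). This includes Hamiltonians which depend H\"older continuously on the whole symbolic sequence $\omega$. Indeed, these are Lipschitz functions of the vector $(\sum_{l\geq0}\beta^l\omega_{\pm(bl+i)})_{0\leq i<b}$ for $\beta$ small and $b$ large, and they extend to $\bbR^{2b}$ by Whitney's construction. For the standard maps $r'=r+\ve v_\pm(\te)$, $\te'=\te+r'$ chosen by a fair coin we obtain a Brownian motion with the variance $\frac14\int(v_+-v_-)^2d\te$ found in \cite{CGK}, now for all smooth $v_\pm$ with zero mean.

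\subsection{Fully coupled case}
Let $N$ be a closed connected symplectic manifold with normalized volume $\mu$, and let $A$ be a $C^\infty$ symplectic Anosov diffeomorphism of $N$. Let $S^t(z,y)$ be a $C^\infty$ function on $[0,1]\times\bbA\times N$ which is bounded together with each of its derivatives, and let $\Phi_t$ be its Hamiltonian isotopy of the product $\bbA\times N$. We consider the orbits $(z_n,y_n)$ of the symplectic diffeomorphism
\begin{equation}\label{2.9}
F=(F_0\times A)\circ\Phi_\ve.
\end{equation}
Now $\bbM$ is the Liouville measure on $\bbA\times N$ and $p=p(y_0,z_0)$. The matrix $a$ is defined by (\ref{2.4}) with the stationary sequence $\xi(n)=A^ny$ on $(N,\mu)$.

\begin{theorem}\label{thm2}
Assume (\ref{2.1}). Then the conclusions of Theorem \ref{thm1} and Remark \ref{rem} hold for the actions $r_n$ along the orbits of (\ref{2.9}).
\end{theorem}

The only randomness here is the choice of the initial point. If $a$ is uniformly positive definite then $\Xi$ leaves every ball. Hence, for $T$ large and $\ve$ small, the actions travel any prescribed distance within $T\ve^{-2}$ iterations for a proportion of initial conditions arbitrarily close to one. For instance, let $A$ be a hyperbolic symplectic automorphism of $\bbT^2$ and
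\[
S^t=V(\te,r)+\cos(2\pi y^{(1)})\sum_{i=1}^d\cos(2\pi\te^{(i)}).
\]
Then $a_j=0$ for $j\ne0$, and the limit is the Brownian motion with covariance $\pi^2t\,\mathrm{Id}$, whatever $V$ and $h$ are.

\section{Preliminary estimates}
\subsection{Conventions and a general lemma}
Until Section \ref{sec5} we deal with (\ref{2.3}). We may assume that $\ve$ is small. Constants $C,c>0$ do not depend on $\ve$, and all time intervals have length at most $(T+1)\ve^{-2}$. Set
\[
m=[\log^2\ve],\qquad K=\ve^{-\eta},\quad0<\eta\leq\eta_0,
\]
so that $m\leq K$ and $e^{-cm}$ is smaller than any power of $\ve$. We write $O^*(x)$ for a quantity bounded by $CK^{C_*}x$, where $C$ may depend on $\eta$ but $C_*$ does not. Only finitely many such bounds occur. So we fix one $C_*\geq1$ for all of them and put $\eta_0=1/(4C_*)$.

Fix an integer $s_0\geq d+1$ and put $s=s_0+4$. A function $u(z,\xi,\xi')$ is called \emph{tame} if it vanishes for $|r|>2K$ and both its Lipschitz constant and its $z$-derivatives of orders $0,\dots,s_0$ are $O^*(1)$. A \emph{past variable at time $n$} is a function of finitely many pairs $(\xi(l),z_l)$, $l\leq n$, whose supremum and Lipschitz constant in the maximum metric are at most $\ve^{-10}$. \emph{Future variables} are defined in the same way with $l\geq n$. Since all our maps preserve volume, each $z_n$ is Lebesgue distributed under $\bbM$.

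\begin{lemma}\label{decouple}
There is $\kappa\in(0,\frac18]$ with the following property. Let $G$ be a past variable at time $n$, let $u$ be tame, $m\leq i,j\leq3m$ and $\bar u(z)=Eu(z,\xi(i),\xi(j))$. Then
\begin{multline}\label{3.1}
\Big|\int G\,\big(u(z_n,\xi(n+i),\xi(n+j))-\bar u(z_n)\big)\,d\bbM\Big|\\
\leq O^*(\ve^\kappa)\int_{|r_n|\leq3K}|G|\,d\bbM+C\ve^{10}.
\end{multline}
If $i=j$ then $\ve^\kappa$ can be replaced by $\ve^{3/2}$. The same holds for future variables and $-3m\leq i,j\leq-m$.
\end{lemma}
\begin{proof}
The first term on the right hand side is needed only in Section \ref{sec5}. Let $G$ depend on the times $n_0\leq l\leq n$. Put $b_l=n-l+[m/3]$ and
\[
\xi'(l)=E(\xi(l)|\cF_{l-b_l,\,l+b_l}),\qquad n_0\leq l\leq n.
\]
All these vectors are $\cF_{-\infty,n+[m/3]}$-measurable. Let $z'_l$ solve (\ref{2.3}) with $\xi'$ in place of $\xi$ and with $z'_{n_0}=z_{n_0}$.

In the metric $\gamma|d\te|+|dr|$ the maps (\ref{2.3}) and their inverses have Lipschitz constants at most $(1+C\gamma)(1+C_\gamma\ve)$. For a small fixed $\gamma$ and small $\ve$ this is at most $e^{c/2}$, where $c$ is from (\ref{2.2}). Hence, for $n_0\leq l\leq n$,
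\[
|z_l'-z_l|\leq C\sum_{l'<l}e^{c(l-l')/2}\rho(b_{l'})\leq Ce^{-cm/3}.
\]
In the integrand of (\ref{3.1}) replace $(\xi(l),z_l)$ by $(\xi'(l),z_l')$ for $l\leq n$. Replace also $\xi(n+i)$ and $\xi(n+j)$ by their conditional expectations on windows of radius $[m/3]$, both in $u$ and in $\bar u$. The integrand changes by $O^*(\ve^{-10}e^{-cm/3})$, and only on a set of measure $O^*(1)$.

For each $\omega$ the map $z_0\mapsto z_n'$ preserves volume, so we can take $(\omega,z'_n)$ as the variables of integration. For fixed $z_n'$ the modified $G$ is $\cF_{-\infty,n+[m/3]}$-measurable, while the second factor is centered and $\cF_{n+m-[m/3],\infty}$-measurable. By the covariance inequality for $\alpha$ (see \cite{Bra}), the expectation of their product is $O^*(\ve^{-10}\alpha([m/3]))$. Integration over $|r_n'|\leq2K$ gives (\ref{3.1}). For future variables we use the inverse maps, starting from the last time on which $G$ depends.
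\end{proof}

\subsection{Limits, resonances and correctors}
Integration by parts in $\te$ gives
\begin{equation}\label{3.2}
\langle\{f,g\}\rangle=-\Div\langle f\,\partial_\te g\rangle.
\end{equation}
We write $S_n=S(\cdot,\xi(n))$, $\tilde S_n=S_n-\bar S$ and $S_{n,j}=S_{n+j}\circ F_0^j$.

\begin{lemma}\label{coef}
The matrices $a_j=a_{-j}$ are symmetric and decay exponentially in $|j|$ in every $C^k$ norm, and $a\geq0$. For a smooth function $\vf=\vf(r)$,
\begin{equation}\label{3.3}
\big\langle E\{\{\vf,\tilde S_0\},S_{0,j}\}\big\rangle=\Div(a_j\nabla\vf).
\end{equation}
\end{lemma}
\begin{proof}
The covariance of bounded Lipschitz functions of $\xi(0)$ and $\xi(j)$ is at most $C(\alpha+\rho)([|j|/3])$, while the derivatives of $F_0^j$ grow linearly in $j$. This gives the decay. Symmetry is seen from (\ref{2.5}), and stationarity shows that $a_{-j}$ is the transpose of $a_j$. The matrix $a$ is the limit of the covariance matrices of $n^{-1/2}\sum_{j=0}^{n-1}\partial_\te\tilde S(F_0^jz,\xi(j))$ under $P\times d\te$, and so $a\geq0$. Finally, (\ref{3.3}) follows from (\ref{3.2}) since $\{\vf,\tilde S_0\}=-\nabla\vf\cdot\partial_\te\tilde S_0$ is centered.
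\end{proof}

The next lemma is the place where convexity is essential.

\begin{lemma}\label{flat}
There is $C_1>0$, independent of $\eta$, with the following property. Let $\psi\in C^s(\bbR^d)$ satisfy
\begin{equation}\label{3.4}
\psi=0\ \mbox{ for }|r|>K,\qquad\|\nabla\psi\|_\infty\leq C,\qquad\|\psi\|_{C^s}\leq CK.
\end{equation}
Then there is $\hat\psi$, vanishing for $|r|>2K$, such that $\|\hat\psi\|_{C^s}=O^*(1)$,
\begin{equation}\label{3.5}
\|\psi-\hat\psi\|_\infty+\|\nabla(\psi-\hat\psi)\|_{L^2}\leq C/K,
\end{equation}
and $k\cdot\nabla\hat\psi(r)=0$ whenever $k\in\bbZ^d$, $0<|k|\leq K$ and $\mathrm{dist}(k\cdot\nu(r),\bbZ)\leq K^{-C_1}$.
\end{lemma}
\begin{proof}
By (\ref{2.1}), $\nu$ is a bi-Lipschitz diffeomorphism of $\bbR^d$. Call a \emph{flat} any nonempty intersection $\La$ of hyperplanes $\{v:\,k\cdot v=l\}$ with $0<|k|\leq K$ and $l\in\bbZ$. Denote by $\La^\perp$ its normal space and put $D_\La(r)=\mathrm{dist}(\nu(r),\La)$.

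There is $C_2=C_2(d)$ such that
\begin{equation}\label{3.6}
D_\La(r),\,D_{\La'}(r)\leq\la\leq K^{-C_2}\ \Longrightarrow\ \La\cap\La'\neq\emptyset\ \mbox{ and }\ D_{\La\cap\La'}(r)\leq K^{C_2}\la.
\end{equation}
Indeed, among the equations defining $\La$ and $\La'$ choose a maximal system with independent vectors $k$. By Cramer's rule its solution set is within $K^C\la$ of $\nu(r)$. On this set each remaining expression $k\cdot v-l$ is a rational constant with denominator at most $K^C$ and modulus at most $K^C\la$. So it vanishes if $C_2$ is large.

For a flat $\La$ and $v\in\La$ let $\pi_\La(r)$ be the point where $h(r')-v\cdot r'$ attains its minimum over $r'\in r+\La^\perp$. This is the only point of $r+\La^\perp$ which $\nu$ maps into $\La$. The map $\pi_\La$ is constant along $\La^\perp$. By (\ref{2.1}) and the implicit function theorem its derivatives are bounded uniformly in $\La$, and $|\pi_\La(r)-r|\leq CD_\La(r)$.

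Take $C_3>C_2+1$ and put $\la_j=K^{-C_3(d+1-j)}$ for $1\leq j\leq d$. Let $\chi_0$ be a smooth function equal to $1$ on $[0,d+1]$ and to $0$ on $[d+2,\infty)$. Starting from $\psi_{d+1}=\psi$ define, for $j=d,\dots,1$,
\[
\psi_j=\psi_{j+1}+\sum_{\mathrm{codim}\,\La=j}g_\La,\qquad g_\La=\chi_0(D_\La/\la_j)\,(\psi_{j+1}\circ\pi_\La-\psi_{j+1}).
\]
We prove by downward induction the following property, which is empty for $j=d+1$:
\begin{equation}\label{3.7}
\nabla\psi_j\perp\La^\perp\ \mbox{ on }\{D_\La\leq j\la_i\}\ \mbox{ for each flat $\La$ of codimension $i\geq j$.}
\end{equation}

Assume (\ref{3.7}) for $j+1$. Let $\La$ have codimension $j$ and let $\La'\ne\La$ have codimension $i\geq j$. We claim that $g_\La=0$ on $\{D_{\La'}\leq(j+\frac12)\la_i\}$ if $\La'\subset\La$, and that $g_\La=0$ on $\{D_{\La'}\leq(d+3)\la_i\}$ otherwise. It suffices to consider $r$ with $D_\La(r)\leq(d+2)\la_j$. Then the segment from $r$ to $\pi_\La(r)$ is parallel to $\La^\perp$ and has length at most $C\la_j$. In the first case $i>j$, $\La^\perp\subset\La'^\perp$ and the segment lies in $\{D_{\La'}\leq(j+1)\la_i\}$. In the second case (\ref{3.6}) shows that $\La''=\La\cap\La'$ is a flat of some codimension $i''>i$. We have $\La^\perp\subset\La''^\perp$, and $D_{\La''}\leq CK^{C_2}\la_i\leq\la_{i''}$ on the segment. In both cases $\psi_{j+1}$ is constant on the segment by the induction hypothesis, which proves the claim.

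By the claim, $\psi_j=\psi_{j+1}$ near $\{D_{\La'}\leq j\la_i\}$ when $\La'$ has codimension $i>j$. Also $\psi_j=\psi_{j+1}\circ\pi_\La$ on $\{D_\La\leq(d+1)\la_j\}$ when $\La$ has codimension $j$. This gives (\ref{3.7}).

The claim shows, as well, that the functions $g_\La$ of the same codimension have disjoint supports. Since $|\psi_{j+1}\circ\pi_\La-\psi_{j+1}|\leq C\la_j\|\nabla\psi_{j+1}\|_\infty$ on the support of the cutoff, we obtain
\begin{gather*}
\|\nabla\psi_j\|_\infty\leq C\|\nabla\psi_{j+1}\|_\infty,\qquad\|\psi_j-\psi_{j+1}\|_\infty\leq C\la_j,\\
\|\psi_j\|_{C^s}\leq C\la_j^{-s}\|\psi_{j+1}\|_{C^s}.
\end{gather*}
Set $\hat\psi=\psi_1$ and $C_1=dC_3$. The difference $\psi-\hat\psi$ is supported at points with $|r|\leq2K$ for which $\nu(r)$ is within $C\la_d$ of one of at most $CK^{d+2}$ hyperplanes. This set has measure at most $CK^{2d+1}\la_d$, and (\ref{3.5}) follows if $C_3\geq2d+3$.
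\end{proof}

Next, set $z_{n,j}=F_0^{-j}z_{n+j}$. Since $F_0$ is symplectic, (\ref{1.1}) gives
\[
z_{n,j+1}=z_{n,j}+\ve X_{S_{n,j}}(z_{n,j})+O^*(\ve^2),\qquad|z_{n,j}-z_n|=O^*(\ve)
\]
for $|j|\leq2m$. Call a function $\vf(r)$ \emph{admissible} if it vanishes for $|r|>2K$ and $\|\vf\|_{C^s}=O^*(1)$. For such $\vf$ put
\[
U_n^\pm(\vf)=\{\vf,\tilde S_n\}(z_{n,\pm m}).
\]
The Taylor formula yields
\begin{align}
\{\vf,\tilde S_n\}(z_n)-U_n^-(\vf)&=\ve\sum_{-m\leq j<0}\{\{\vf,\tilde S_n\},S_{n,j}\}(z_n)+O^*(\ve^2),\label{3.8}\\
U_n^+(\vf)-U_n^-(\vf)&=\ve\sum_{-m\leq j<m}\{\{\vf,\tilde S_n\},S_{n,j}\}(z_n)+O^*(\ve^2).\label{3.9}
\end{align}

\begin{lemma}\label{step}
Let $\psi$ and $\hat\psi$ be as in Lemma \ref{flat}. There are a function $\Psi$ on $\bbA$ with $|\Psi-\psi|\leq C/K$ and tame functions $u_j$, $-m\leq j\leq0$, such that
\begin{equation}\label{3.10}
\Psi(z_{n+1})-\Psi(z_n)=\ve U_n^-(\hat\psi)+\ve^2\sum_{j=-m}^0u_j(z_n,\xi(n),\xi(n+j))+O^*(\ve^3)
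\end{equation}
and
\begin{equation}\label{3.11}
\sum_{j=-m}^0\langle Eu_j(\cdot,\xi(0),\xi(j))\rangle=\cL\hat\psi+O^*(\ve).
\end{equation}
\end{lemma}
\begin{proof}
Set $\Psi=\hat\psi+\ve w$, where
\[
w(\te,r)=-\sum_{0<|k|\leq K}\frac{2\pi i\,k\cdot\nabla\hat\psi(r)}{1-e^{2\pi ik\cdot\nu(r)}}\,\bar S_k(r)e^{2\pi ik\cdot\te}.
\]
By Lemma \ref{flat} each denominator has modulus at least $cK^{-C_1}$ on the support of its numerator. Hence $\|w\|_{C^{s-1}}=O^*(1)$ and $|\Psi-\psi|\leq C/K$. The harmonics of $\bar S$ with $|k|>K$ contribute less than any power of $\ve$, and so
\begin{equation}\label{3.12}
w-w\circ F_0=\{\hat\psi,\bar S\}+O^*(\ve^2)\quad\mbox{in }C^1.
\end{equation}
Expand $\Psi\circ F_0=\hat\psi+\ve w\circ F_0$ along $\Phi_t^{\xi(n)}$. Using (\ref{3.12}) we get
\begin{gather}
\Psi(z_{n+1})-\Psi(z_n)=\ve\{\hat\psi,\tilde S_n\}(z_n)+\ve^2u_0(z_n,\xi(n))+O^*(\ve^3),\nonumber\\
u_0=\tfrac12\{\{\hat\psi,S\},S\}+\{w\circ F_0,S\}+\tfrac12\{\hat\psi,\partial_tS^t|_{t=0}\}.\label{3.13}
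\end{gather}
Together with (\ref{3.8}) this gives (\ref{3.10}), where $u_j$ for $j<0$ are the summands in (\ref{3.8}).

The last term in (\ref{3.13}) has zero average in $\te$. So by (\ref{3.3}) and (\ref{3.12}),
\[
\langle Eu_0\rangle=\tfrac12\Div(a_0\nabla\hat\psi)+\tfrac12\langle\{w+w\circ F_0,\bar S\}\rangle+O^*(\ve^2).
\]
For $0<|k|\leq K$ the $k$-th Fourier coefficient of $w+w\circ F_0$ equals $c_k\bar S_k$, where $c_k=2\pi(k\cdot\nabla\hat\psi)\cot(\pi k\cdot\nu)$ is even in $k$. Therefore
\[
\langle(w+w\circ F_0)\,\partial_\te\bar S\rangle=-2\pi i\sum_{0<|k|\leq K}k\,c_k|\bar S_k|^2=0,
\]
and the bracket has zero average by (\ref{3.2}). Now (\ref{3.11}) follows from Lemma \ref{coef} since $\frac12a_0+\sum_{j<0}a_j=\frac12a$.
\end{proof}

\subsection{Moment and averaging estimates}
The sums of $U_n^-$ and of $U_n^+$ behave as a forward and a backward martingale, respectively. It is crucial that only the first derivative of $\vf$ enters the following bound.

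\begin{lemma}\label{moment}
Let $\vf$ be admissible, $\ell\in\{2,4\}$, $n_1<n_2$ and $t=\ve^2(n_2-n_1)$. Then
\begin{equation}\label{3.14}
\Big\|\ve\sum_{n_1\leq n<n_2}U_n^\pm(\vf)\Big\|_{L^\ell(\bbM)}\leq Cm\sqrt t\,\big(\|\nabla\vf\|_{L^\ell}+\ve^{1/4}\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $b=\|\nabla\vf\|_{L^\ell}+\ve^{1/4}$ and consider $U^-$. It suffices to bound the sum over one residue class modulo $m$ by $Cb\sqrt t$. Let $X=\ve U^-_n(\vf)$ be one of its terms and let $M$ be the sum of the preceding ones. Since $|X|\leq C\ve|\nabla\vf(r_{n-m})|$, we have $\|X\|_\ell\leq C\ve b$.

The power $M^{\ell-1}$ is a past variable at time $n-m$, and $X/\ve$ is a centered tame function of $z_{n-m}$ and $\xi(n)$. By Lemma \ref{decouple} with $i=j=m$ and the H\"older inequality,
\[
\Big|\int M^{\ell-1}X\,d\bbM\Big|\leq O^*(\ve^{5/2})\|M\|_\ell^{\ell-1}+C\ve^{11}\leq C\ve^2b\|M\|_\ell^{\ell-1}+C(\ve b)^\ell.
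\]
Now integrate the inequality $(M+X)^\ell\leq M^\ell+\ell M^{\ell-1}X+C(M^{\ell-2}X^2+X^\ell)$ and sum over the terms. If $x$ is the largest $L^\ell$ norm of a partial sum, we obtain
\[
x^\ell\leq Ct\,(bx^{\ell-1}+b^2x^{\ell-2}+\ve^{\ell-2}b^\ell).
\]
As $\ve^2\leq t\leq T+1$, this gives $x\leq Cb\sqrt t$. For $U^+$ we add the terms in decreasing order of $n$ and use future variables at time $n+m$.
\end{proof}

\begin{lemma}\label{average}
Let $G$ be a past variable at time $n_1-2m$ with $|G|\leq1$ and $G=0$ for $|r_0|>R$. Let $u$ be tame, $|j|\leq m$ and $\bar u=Eu(\cdot,\xi(0),\xi(j))$. Then
\[
\ve^2\sum_{n_1\leq n<n_2}\int G\,\big(u(z_n,\xi(n),\xi(n+j))-\langle\bar u\rangle(r_n)\big)\,d\bbM=O^*(\ve^\kappa).
\]
\end{lemma}
\begin{proof}
Note that $G$ is bounded in $L^1(\bbM)$ and in $L^2(\bbM)$. Replace $z_n$ by $F_0^{2m}z_{n-2m}$, apply Lemma \ref{decouple} at time $n-2m$ and then return to $z_n$. This replaces $u$ by $\bar u(z_n)$ with a total error $O^*(\ve^\kappa)$.

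Let $v=\bar u-\langle\bar u\rangle$, $L=[\ve^{-1/4}]$ and $v^L=L^{-1}\sum_{l=0}^{L-1}v\circ F_0^l$. Since $|z_{n+l}-F_0^lz_n|\leq C\ve l^2$, shifting the index of summation gives
\[
\ve^2\sum_nv(z_n)=\ve^2\sum_nv^L(z_n)+O^*(\ve L^2).
\]
For $k\neq0$ the function $|L^{-1}\sum_{l<L}e^{2\pi ilk\cdot x}|^2$ has integral $1/L$ over each unit cube. The map $\nu$ is bi-Lipschitz and the Fourier coefficients of $v$ are $O^*(|k|^{-d})$. So by the Parseval identity $\|v^L\|_{L^2}^2=O^*(1/L)$. As $z_n$ is Lebesgue distributed, $\int|Gv^L(z_n)|\,d\bbM=O^*(\ve^{1/8})$ and the lemma follows.
\end{proof}

\section{Strong approximations}\label{sec4}
Denote by $E_Q$ the expectation with respect to $Q$. Let $\chi$ be a smooth function on $\bbR^d$ with $0\leq\chi\leq1$, $\chi=1$ for $|r|\leq\frac12$ and $\chi=0$ for $|r|\geq1$. The following estimate is the main step of the proof.

\begin{lemma}\label{mart}
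There is $\del_1>0$ such that the following holds if $\del\leq\del_1$ in (\ref{2.7}). Let $0\leq n_1\leq n_2\leq T\ve^{-2}$ and let $G$ be a past variable at time $n_1$ with $|G|\leq1$ and $\mathrm{Lip}\,G\leq\ve^{-1}$. Then for all $\psi\in C^s(\bbR^d)$,
\begin{equation}\label{4.1}
\Big|E_Q\,G\Big(\psi(r_{n_2})-\psi(r_{n_1})-\ve^2\sum_{n_1\leq n<n_2}\cL\psi(r_n)\Big)\Big|\leq C\ve^{\del_1}\|\psi\|_{C^s}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\eta\leq\eta_0$ so small that $K^{C_*}\ve^\kappa\leq1/K$ and put $\del_1=\eta/4$. Let $\|\psi\|_{C^s}=1$ and assume first that $\psi=0$ for $|r|>K$. The first $2m$ steps contribute $O(\ve m)$ to (\ref{4.1}). After discarding them we can apply Lemma \ref{average} to $G'=\ve^\del pG$.

Sum (\ref{3.10}) over $n$ and integrate against $G'$. By Lemma \ref{decouple} with $i=j=m$, the terms $\ve U_n^-(\hat\psi)$ contribute $O^*(\ve^{1/2})$ in total. To the remaining terms we apply Lemma \ref{average} and (\ref{3.11}). Since $|\Psi-\psi|\leq C/K$, we arrive at
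\begin{equation}\label{4.2}
\Big|\int G'\Big(\psi(r_{n_2})-\psi(r_{n_1})-\ve^2\sum_n\cL\hat\psi(r_n)\Big)d\bbM\Big|\leq C/K.
\end{equation}

Next, let $\vf=\psi-\hat\psi$, which is admissible. By (\ref{3.9}) and Lemmas \ref{coef} and \ref{average},
\[
2\ve^2\sum_n\int G'\cL\vf(r_n)\,d\bbM=\int G'\,\ve\sum_n\big(U_n^+(\vf)-U_n^-(\vf)\big)\,d\bbM+O^*(\ve^\kappa).
\]
By the Cauchy--Schwarz inequality, Lemma \ref{moment} with $\ell=2$ and (\ref{3.5}), the right hand side is at most $Cm/K$ in modulus. Together with (\ref{4.2}) this bounds the left hand side of (\ref{4.1}) by $C\ve^{-\del}m/K\leq C\ve^{\del_1}$.

Applying what has been proved to $G=1$ and the function $\chi(2r/K)$ we get $Q\{|r_n|>K/2\}\leq C(K^{-2}+\ve^{\del_1})$ for all $n\leq T\ve^{-2}$. So a general $\psi$ can be replaced by $\chi(r/K)\psi(r)$ at the cost of $C\ve^{\del_1}$.
\end{proof}

We split time into blocks. For $\beta\in(0,1)$ set
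\[
\tau=\ve^2[\ve^{\beta-2}],\qquad l_k=k\tau\ve^{-2},\qquad J=[T/\tau],\qquad Y_k=r_{l_k}.
\]

\begin{lemma}\label{skeleton}
There is $\beta>0$ such that if $\del\leq\del_1$ then
\[
|E_Q\Gamma(Y_0,\dots,Y_J)-E\Gamma(\Xi(0),\Xi(\tau),\dots,\Xi(J\tau))|\leq C\ve^\beta
\]
for every function $\Gamma$ with $|\Gamma|\leq1$ which is $1$-Lipschitz in the maximum metric.
\end{lemma}
\begin{proof}
Let $P_t$ be the semigroup of $\Xi$. We use Oleinik's estimate, which needs no ellipticity (see Section 3.2 in \cite{SV}): if $\psi$ has bounded derivatives of all orders then $\|P_t\psi\|_{C^k}\leq C_k\|\psi\|_{C^k}$ for $t\leq T$. We claim that for $G$ as in Lemma \ref{mart} with $n_1=l_k$,
\begin{equation}\label{4.3}
|E_Q\,G\,(\psi(Y_{k+1})-P_\tau\psi(Y_k))|\leq C\ve^{\del_1/2}\|\psi\|_{C^{s+2}}.
\end{equation}
Let $\|\psi\|_{C^{s+2}}=1$ and split $[l_k,l_{k+1}]$ into at most $C\ve^{-\del_1/2}$ intervals $[n,n']$ with $\Delta=\ve^2(n'-n)\leq\ve^{\del_1/2}$. On such an interval put $f=P_{\ve^2(l_{k+1}-n')}\psi$, so that $P_\Delta f=f+\Delta\cL f+O(\Delta^2)$. Applying (\ref{4.1}) first to $f$ and then to $\cL f$ we get
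\[
|E_Q\,G\,(f(r_{n'})-P_\Delta f(r_n))|\leq C(\ve^{\del_1}+\Delta^2).
\]
These differences telescope, which gives (\ref{4.3}).

Let $\Xi^x$ be the diffusion starting at $x$ and set
\[
\Gamma_k(x_0,\dots,x_k)=E\Gamma\big(x_0,\dots,x_k,\Xi^{x_k}(\tau),\dots,\Xi^{x_k}((J-k)\tau)\big).
\]
Since the coefficients of (\ref{2.6}) are Lipschitz, $E\sup_{t\leq T}|\Xi^x(t)-\Xi^{x'}(t)|\leq C|x-x'|$. So all $\Gamma_k$ have Lipschitz constants at most $C$. By the Markov property $\Gamma_k$ is obtained by applying $P_\tau$ to the last variable $x$ of $\Gamma_{k+1}$ and evaluating at $x_k$.

For a small $\la>0$ multiply $\Gamma_{k+1}$ by $\chi(\la x)$ and convolve the product in $x$ with the kernel whose Fourier transform is $\chi(\la\zeta)$. The result is bounded by $C$ and differs from $\Gamma_{k+1}$ by at most $C\la$ when $|x|\leq1/(2\la)$. It has the form
\[
\int_{|\zeta|\leq1/\la}g_\zeta(x_0,\dots,x_k)\,e^{i\zeta\cdot x}d\zeta,\qquad\sup|g_\zeta|+\mathrm{Lip}\,g_\zeta\leq C\la^{-d}.
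\]
By (\ref{4.1}) for the function $\chi(4\la r)$, we have $Q\{|Y_k|>1/(4\la)\}\leq C(\la^2+\ve^{\del_1})$ for all $k\leq J$. Also $E|\Xi^x(\tau)-x|^2\leq C$. Hence (\ref{4.3}) with $\psi(x)=e^{i\zeta\cdot x}$ yields
\[
|E_Q\Gamma_{k+1}(Y_0,\dots,Y_{k+1})-E_Q\Gamma_k(Y_0,\dots,Y_k)|\leq C(\la+\la^{-2d-s-2}\ve^{\del_1/2}).
\]
Take $\la=\ve^{2\beta}$ with $\beta=\del_1/(4(2d+s+3))$. Then the right hand side is $C\ve^{2\beta}$, and it remains to sum over $k<J\leq C\ve^{-\beta}$.
\end{proof}

With this $\beta$ fixed, we estimate oscillations inside blocks by using Section 3 again, with a smaller $\eta$.

\begin{lemma}\label{osc}
If $\eta>0$ is small enough then outside a set of $\bbM$-measure at most $C/K$ we have $\max_{l_k\leq n\leq l_{k+1}}|r_n-Y_k|\leq C/K$ for all $k\leq J$ with $|Y_k|\leq K/4$.
\end{lemma}
\begin{proof}
Let $\psi$ be a coordinate of $\chi(r/K)r$. It satisfies (\ref{3.4}), and so by Lemma \ref{step},
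\[
\max_{l_k\leq n\leq l_{k+1}}|\psi(r_n)-\psi(Y_k)|\leq C/K+O^*(\tau)+Z_k,
\]
where $Z_k=\max_{l_k\leq n\leq l_{k+1}}|\ve\sum_{l_k\leq i<n}U_i^-(\hat\psi)|$. By Lemma \ref{moment} the fourth moment of such a sum over any interval of $t\ve^{-2}$ steps is $O^*(t^2)$. Dyadic chaining (see \cite{Mor}) then gives $\int Z_k^4\,d\bbM=O^*(\tau^2)$, whence
\[
\bbM\{\max_{k\leq J}Z_k>\tau^{1/8}\}=O^*(\tau^{1/2}).
\]
Choose $\eta$ so that $K^{C_*}\tau^{1/8}\leq1/K$. Then, outside a set of measure $C/K$, the vector $\chi(r_n/K)r_n$ oscillates by at most $C/K$ in each block. Since $|r_{n+1}-r_n|\leq C\ve$, an orbit with $|Y_k|\leq K/4$ cannot leave the ball $|r|\leq K/2$ during the $k$-th block, and the assertion follows.
\end{proof}

Now we can complete the proof of Theorem \ref{thm1}. By the Strassen--Dudley theorem (see Sections 11.3 and 11.6 in \cite{Du}), two laws on a Polish space at bounded Lipschitz distance $x$ can be coupled so that the distance exceeds $C\sqrt x$ with probability at most $C\sqrt x$, where $C$ is an absolute constant. So by Lemma \ref{skeleton} there is a coupling in which
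\[
\max_{k\leq J}|Y_k-\Xi(k\tau)|\leq C\ve^{\beta/2}
\]
outside an event of probability $C\ve^{\beta/2}$. We extend it to the whole paths by means of regular conditional distributions.

Let $\eta$ and $K=\ve^{-\eta}$ be as in Lemma \ref{osc}. The coefficients of (\ref{2.6}) are bounded. Hence, outside an event of probability $C(\tau^{1/2}+K^{-2})$, the diffusion stays in the ball $|r|\leq K/8$ and oscillates by at most $\tau^{1/8}$ in each block. The exceptional set of Lemma \ref{osc} has $Q$-probability at most $C\ve^{\eta-\del}$. Thus (\ref{2.8}) holds with $\del=\min(\del_1,\beta/8,\eta/2)$. \qed

\section{Fully coupled case}\label{sec5}
In this section $\xi(n)$ stands for $y_n$ in pathwise identities and in integrals with respect to $\bbM$. The expectation $E$ of a function of the fast motion still refers to the unperturbed sequence $A^ny$. Tame functions are now required to be $O^*(1)$ in the $C^{s_0}$ norm in all their variables, which is true for all tame functions used above.

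The measure $\bbM$ is $F$-invariant and (\ref{1.1}) holds. Lemma \ref{coef} remains true since $A$ is exponentially mixing. In Lemma \ref{step} the function $u_0$ acquires the additional term $\frac12\{\{\hat\psi,S\},S\}_N$, where $\{\cdot,\cdot\}_N$ is the Poisson bracket on $N$. This term has zero $\mu$-mean, so (\ref{3.11}) is unchanged. All other arguments use the fast motion only through Lemma \ref{decouple}. Thus Theorem \ref{thm2} will follow once we prove that lemma for (\ref{2.9}).

The difficulty is that the motion of $y$ is perturbed by $O(\ve)$, while we need the accuracy $\ve^{3/2}$. It is resolved by observing that, up to an error of order almost $\ve^2$, this motion is a composition of $\mu$-preserving maps. For such compositions we rely on the following known result.

\begin{theorem}[\cite{GL}, \cite{DFGV}]\label{GL}
There are an integer $s_0$ and a cone field around the unstable bundle of $A$ with the following property. Consider a family of discs $D\subset N$ of the unstable dimension which are tangent to the cones and are parametrized by $C^{s_0}$-bounded embeddings with differentials bounded below. Then there are $C>0$, $\vt<1$ and a $C^{s_0}$-neighborhood $\mathcal U$ of $A$ such that
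\begin{equation}\label{5.1}
\Big|\int_Dg\,u\Big|\leq C\vt^j\|g\|_{C^{s_0}}\|f\|_{C^{s_0}},\qquad\Big|\int_DZu\Big|\leq C\vt^j\|Z\|_{C^{s_0}}\|f\|_{C^{s_0}}.
\end{equation}
Here $\int fd\mu=0$, $u$ is the composition of $f$ with any $j\geq0$ diffeomorphisms from $\mathcal U$ preserving $\mu$, $g$ is a compactly supported function on $D$, and $Z$ is a compactly supported vector field along $D$, not necessarily tangent to it.
\end{theorem}

To match this with the references, note that both integrals are controlled by the norm of $u$ in the space $\mathcal B^{1,1}$ of \cite{GL} built for $A^{-1}$. Composition with a $\mu$-preserving map is the transfer operator of its inverse. Products of such operators contract the zero mean subspace exponentially, by the uniform Lasota--Yorke inequality, the spectral gap and the perturbation bound of \cite{GL}; this is shown in Section 3 of \cite{DFGV}, following \cite{CR}. We may assume that $s_0\geq d+1$.

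With the metric on $\bbA$ from the proof of Lemma \ref{decouple}, the map $F_0\times A$ is partially hyperbolic with bounded derivatives, and $F$ is $O(\ve)$-close to it in each $C^k$. We use the following standard properties of the strong unstable foliation of $F$ (see \cite{HPS} and \cite{PS}), which hold uniformly for small $\ve$. A plaque means a disc of a fixed small radius in a leaf, and we increase $\vt<1$ if necessary.

\begin{itemize}
\item[(a)] Plaques are bounded in each $C^k$ and are graphs over discs in $N$ whose tangent spaces tend to the unstable bundle of $A$ as $\ve\to0$. The derivatives of $F^{-l}$ of orders $1,\dots,k$ along a plaque are at most $C_k\vt^l$.
\item[(b)] If $g$ is a compactly supported density on a plaque then its image under $F^l$, $l\geq0$, is a sum of compactly supported densities $g_i$ on plaques with $\sum_i\|g_i\|_{C^{s_0}}\leq C\|g\|_{C^{s_0}}$.
\item[(c)] We have $\bbM=\int g_D\,\mathrm{vol}_D\,d\pi(D)$, where the $g_D$ are compactly supported densities on plaques $D$, $\|g_D\|_{C^{s_0}}\leq C$ and $\int\mathrm{vol}_D\,d\pi(D)\leq C\bbM$.
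\end{itemize}
Properties (b) and (c) are bounded distortion and the product formula for conditional densities, combined with smooth partitions of unity.

The telescoping argument in the next proof is of the type used in \cite{Do}.

\begin{lemma}\label{plaque}
Let $g$ be compactly supported on a plaque $D$, let $\int fd\mu=0$ and $0\leq j\leq3m$. Then
\begin{equation}\label{5.2}
\Big|\int_Dg\,f(y_j)\Big|\leq C(\vt^j+\ve^2j^2)\|g\|_{C^{s_0}}\|f\|_{C^{s_0}}.
\end{equation}
\end{lemma}
\begin{proof}
First, the derivatives of $z$ along plaques are $O(\ve)$. Indeed, write
\[
z_0=F_0^Lz_{-L}+\sum_{l=1}^L(F_0^{l-1}z_{-l+1}-F_0^lz_{-l}).
\]
The $l$-th summand is a function of $(z_{-l},y_{-l})$ whose $C^k$ norm is at most $C\ve l^C$. By (a) its derivatives along a plaque are at most $C\ve l^C\vt^l$, and those of the first term tend to zero as $L\to\infty$.

Let $z_*$ be the $z$-coordinate of a point of $D$. Let $A_i$ be the time $\ve$ map of the Hamiltonian $S^t(F_0^iz_*,\cdot)$ on $N$, followed by $A$. These maps preserve $\mu$ and belong to $\mathcal U$. Put $f_i=f\circ A_{j-1}\circ\dots\circ A_i$ and $f_j=f$. Then
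\begin{equation}\label{5.3}
f(y_j)=f_0(y_0)+\sum_{i=0}^{j-1}\big(f_{i+1}(y_{i+1})-f_{i+1}(A_iy_i)\big).
\end{equation}
Assume that $g$ and $f$ have norm one. By (\ref{5.1}) the first term contributes at most $C\vt^j$ to (\ref{5.2}).

For the $i$-th summand we push $g$ forward by $F^i$ and use (b). On each resulting plaque $z_i-F_0^iz_*$ is $O(\ve(i+1)^2)$ in every $C^k$. For its values this follows from (\ref{1.1}), and for its derivatives from the first paragraph. The $N$-component of $\Phi_\ve$ differs by $O(\ve^2)$ from the time $\ve$ map with $z$ frozen, and the $z$-derivatives of the latter are $O(\ve)$. Hence $y_{i+1}$ and $A_iy_i$, regarded as embeddings of the plaque into $N$, are $O(\ve^2(i+1)^2)$-close in every $C^k$.

Join these embeddings by the geodesic homotopy. By (a) all intermediate discs belong to a fixed family as in Theorem \ref{GL}. The derivative of the integral of $f_{i+1}$ in the homotopy parameter has the form of the second integral in (\ref{5.1}), where $Z$ is the velocity of the homotopy multiplied by the density. Summing over the plaques we see that the $i$-th summand in (\ref{5.3}) contributes at most $C\ve^2(i+1)^2\vt^{j-i-1}$, and (\ref{5.2}) follows.
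\end{proof}

\begin{lemma}
Lemma \ref{decouple} holds for the map (\ref{2.9}).
\end{lemma}
\begin{proof}
Let $i\leq j$ and $[m/2]\leq l\leq j$, and decompose $\bbM$ by (c) in the variable $(z_{n+l},y_{n+l})$. By (a) both $G$ and $z_n$ vary on each plaque by at most $C\ve^{-10}\vt^{m/2}$. So we can treat them as constants there, with a total error smaller than any power of $\ve$. Only plaques on which $|r_n|\leq3K$ contribute, and by (c) the $\pi$-integral of $|G|$ over these plaques is at most $C\int_{|r_n|\leq3K}|G|\,d\bbM$, up to a similar error.

If $i=j$, take $l=[m/2]$ and apply Lemma \ref{plaque} to $f(y)=u(z_n,y,y)-\bar u(z_n)$. This gives (\ref{3.1}) with $\ve^{3/2}$.

Let $0<j-i\leq c|\log\ve|$, where $c$ is small. Then $y_{n+j}$ is within $C\ve^{1/2}$ of $A^{j-i}y_{n+i}$, and $u(z,y,A^{j-i}y)$ has $C^{s_0}$ norm $O^*(\ve^{-1/2})$. So the previous case gives (\ref{3.1}) with $\ve^{1/2}$.

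If $j-i>c|\log\ve|$, take $l=[(i+j)/2]$. Now $y_{n+i}$ varies on each plaque by at most $C\vt^{(j-i)/2}$, which is at most $C\ve^\kappa$ for a suitable $\kappa\in(0,\frac18]$. By Lemma \ref{plaque} we can replace $u$ by $\int u(z_n,y_{n+i},y')\,d\mu(y')$ within the error allowed in (\ref{3.1}). By the first case we can then replace it by $\iint u(z_n,y,y')\,d\mu(y)d\mu(y')$. This double integral differs from $\bar u(z_n)$ by $O^*(\ve^\kappa)$, after decreasing $\kappa$ if necessary, since $A$ is exponentially mixing.

Finally, $F^{-1}$ has the form (\ref{2.9}) with $F_0^{-1}$, $A^{-1}$ and another Hamiltonian isotopy with bounded derivatives. Convexity was not used in this proof or in Lemma \ref{plaque}, so the same argument applies to future variables. This completes the proof of the lemma and of Theorem \ref{thm2}.
\end{proof}

\end{document}
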